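\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\cx{\le_{\mathrm{cx}}}

\begin{document}

\title{Talagrand's convexity problem\\ beyond the Gaussian case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Talagrand's convexity problem asks whether a bounded number of Minkowski additions turns every set of large measure in $\R^n$ into a set that contains a large convex set. For the Gaussian measure, Hua, Song and Tudose recently showed that the answer is yes. This paper gives a positive answer for all products of log-concave measures, including the uniform measure on the cube and the exponential measure. The main tool is optimal transport under a mean-independence constraint. First, we show that a random vector whose Laplace transform is dominated by that of a symmetric log-concave product vector $Y$ is a sum of a universal number of copies of $Y$. Second, we obtain the convexity statement by duality, together with a version for the discrete cube.
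\end{abstract}

\section{Introduction}

For $A\subset\R^n$, write $A^{+q}$ for the Minkowski sum of $q$ copies of $A$. Talagrand \cite{tal95,tal10} asked whether there is an integer $q$, independent of $n$, such that $A^{+q}$ contains a convex set of Gaussian measure $1/2$ whenever $A$ is balanced and has Gaussian measure at least $3/4$. Song \cite{song} showed that this amounts to writing every subgaussian vector as a sum of a bounded number of standard Gaussian vectors, with arbitrary dependence between the terms. Hua, Song and Tudose \cite{hst} then solved the problem. They proved that three terms suffice for a vector dominated by the Gaussian in the convex order, and such domination holds for subgaussian vectors, up to a constant, by a theorem of van Handel \cite{vh}.

The question makes sense for other measures, but the Gaussian theorem does not answer it for the two most basic ones. A Gaussian vector is not a sum of vectors from the cube, and an exponential vector is not subgaussian. To our knowledge both cases have remained open.

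\smallskip

Our approach starts from the analysis of vector quantile regression by Carlier, Chernozhukov and Galichon \cite{ccg}. They couple a data vector with a latent variable under a constraint on its conditional mean. The Lagrange multiplier of this constraint acts linearly on the data, so the dual potential is convex. The multiplier exists because convexity bounds it once the affine invariance of the dual problem has been removed. We use this construction twice. In regularized form, it produces couplings whose conditional laws are log-concave. In its original form, it produces the convex set we are looking for.

\smallskip

The aim of this paper is to solve the convexity problem for every product of log-concave measures. We prove two results.

\begin{itemize}
\item \textbf{A representation as a bounded sum:} there is a universal integer $q$ such that, if $Y$ has independent coordinates with even log-concave densities and
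\begin{equation}\label{laplace}
\E e^{t\cdot X}\le \E e^{t\cdot Y}\quad\mbox{for all } t\in\R^n,
\end{equation}
then $X$ has the law of $Y^1+\dots+Y^q$, where each $Y^j$ has the law of $Y$ (theorem \ref{repr}). Conversely, any such sum divided by $q$ satisfies \eqref{laplace}. The central case is the cube (theorem \ref{cube}). It rests on a fixed point argument, which prescribes the conditional mean of a truncated Gaussian vector, and on a way of splitting a bounded martingale into bounded martingales with orthogonal coordinates.

\item \textbf{Large convex sets in sumsets:} if $\mu$ is a symmetric product of log-concave measures and $\mu(A)\ge 3/4$, then $A^{+q}$ contains a convex set of measure at least $1/2$, for a universal $q$. For an arbitrary product of log-concave measures the same holds with $A^{+(q+1)}-A^{+q}$, and differences are then needed. Both thresholds can be changed (theorem \ref{convex}), and there is a counterpart on $\{-1,1\}^n$ (corollary \ref{discrete}).
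\end{itemize}

Several ingredients come from earlier work. The use of a coupling with log-concave conditional laws to decompose a random vector is the idea of \cite{hst}, and section \ref{gauss} is essentially their argument. The duality between sums and convex subsets, and the enlargement of a set by a Steinhaus argument, are adapted from \cite{song}. Sums of uniform variables on the line were studied in \cite{mww}. Our first result implies that $X$ is dominated by $qY$ in the convex order. Comparisons of this kind belong to the theory of canonical and Bernoulli processes \cite{tal94,latala,bl}, and we do not claim them as new. The new point is the exact representation, which is what the convexity problem requires. We do not optimize constants, and we do not treat log-concave measures that are not products.

\smallskip

Section \ref{gauss} builds Gaussian couplings from the mean-independence constraint. Section \ref{seccube} treats the cube. Section \ref{secprod} passes to general product measures and then to convex sets. Two proofs are postponed to the appendix.

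\section{Gaussian couplings and mean independence}\label{gauss}

Throughout, $G$ is a standard Gaussian vector in $\R^n$, $U$ is uniform on $[-1,1]^n$ and $\eps$ is uniform on $\{-1,1\}^n$. The scalar product is $t\cdot x$ and the Euclidean norm is $|t|$. All other operations on vectors act coordinate by coordinate.

We say that $X$ is a \emph{sum of $q$ copies of $Y$} if it has the law of $Y^1+\dots+Y^q$, where each $Y^j$ has the law of $Y$. No independence is required. By enlarging the probability space we can make the identity hold almost surely while keeping all variables constructed earlier, and we do so without comment. By tightness, the property is preserved when $X$ converges in law.

\subsection{Subgaussian vectors}

We write $X\cx Y$ if $\E f(X)\le\E f(Y)$ for every convex $f$. We call $X$ \emph{$s$-subgaussian} if $\E e^{t\cdot X}\le e^{s^2|t|^2/2}$ for all $t$. By H\"older's inequality, the constants $s$ add up under sums of vectors. We shall use the following consequence of the majorizing measure theorem.

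\begin{thm}\label{vh}
\textbf{(van Handel \cite{vh})} There is a universal $\lambda\in(0,1]$ such that every $\sqrt\lambda$-subgaussian vector $X$ in $\R^n$ satisfies $X\cx G/4$.
\end{thm}

For a bounded vector, only small values of $t$ need to be checked.

\begin{lem}\label{small}
Suppose that $\|X\|_\infty\le b$ and that $\E e^{t\cdot X}\le e^{v|t|^2}$ whenever $\|t\|_\infty\le\theta$. Then $X$ is $s$-subgaussian with $s^2=2\max(v,b/\theta)$.
\end{lem}

\begin{proof}
If $|t_i|>\theta$, then $t_iX_i\le (b/\theta)t_i^2$. Apply the hypothesis to the other coordinates of $t$.
\end{proof}

\subsection{Existence of multipliers}

Let $\omega$ be a random label with $\PP(\omega=k)=p_k>0$ for $k=1,\dots,\ell$, and set
\[
\mathcal X:=\{x=(x_1,\dots,x_\ell)\in(\R^n)^\ell\;:\;x_\omega\cx G/2\}.
\]
This set is convex and compact. For $x\in\mathcal X$ we want to couple $\omega$ and $G$ under the mean-independence constraint
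\begin{equation}\label{meanind}
\E(G-x_\omega\,|\,\omega)=0 .
\end{equation}
As in \cite{ccg}, each label receives a scalar multiplier $a_k$ for its mass and a vector multiplier $h_k$ for \eqref{meanind}. We use the entropic version of the dual problem (see \cite{ccdg,cms,hst}), in which a maximum of affine functions is replaced by a soft maximum:
\begin{equation}\label{dual}
\inf_{(a,h)}\ \E\psi(G)-\sum_kp_k(a_k+h_k\cdot x_k),\qquad
\psi(g):=\log\sum_kp_ke^{a_k+h_k\cdot g}.
\end{equation}
The next result is proved in the appendix.

\begin{thm}\label{exist}
For $x\in\mathcal X$, problem \eqref{dual} has a unique solution with $\sum_kp_k(a_k,h_k)=0$, and this solution is continuous in $x$. The formula
\begin{equation}\label{coupling}
\PP(\omega=k\,|\,G=g)=p_ke^{a_k+h_k\cdot g-\psi(g)}
\end{equation}
defines a coupling of $\omega$ and $G$ that satisfies \eqref{meanind}.
\end{thm}

Call a probability measure a \emph{Gaussian contraction} if it is the law of $F(G)$ for some $1$-Lipschitz map $F:\R^n\to\R^n$. Caffarelli's theorem \cite{caff} states that a probability measure with a log-concave density with respect to the standard Gaussian measure is a Gaussian contraction. Since $\psi$ is convex, this applies to the law of $G$ given $\omega$ in \eqref{coupling}. The Gaussian Poincar\'e and concentration inequalities then give
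\begin{equation}\label{conc}
\mathrm{Var}(G_i\,|\,\omega)\le1,\qquad
\PP\big(|G_i-x_{\omega,i}|>r\,\big|\,\omega\big)\le2e^{-r^2/2}.
\end{equation}

\subsection{Brownian representation}\label{brown}

We now recall how a centered Gaussian contraction splits into two Gaussian vectors (see \cite{em,song}). We add some auxiliary noise, which will be needed for the cube.

Let $F$ be $1$-Lipschitz, let $d\ge1$, and let $B^1,\dots,B^d,\tilde B^1,\dots,\tilde B^d$ be independent Brownian motions in $\R^n$ with filtration $(\mathcal F_t)$. By It\^o's formula,
\[
Z(t):=\E\big(F(B^1(1))\,|\,\mathcal F_t\big)-\E F(G)=\int_0^t\sigma\,dB^1,\qquad t\in[0,1].
\]
Here $\sigma$ is the Jacobian matrix of a Gaussian average of $F$, so $\sigma\sigma^T\le I$. For $a=1,\dots,d$, set
\[
d\xi^a=\sigma\,dB^a+(I-\sigma\sigma^T)^{1/2}d\tilde B^a,\qquad
d\eta^a=\sigma\,dB^a-(I-\sigma\sigma^T)^{1/2}d\tilde B^a ,
\]
starting from $0$. By L\'evy's theorem, each of $\xi=(\xi^a_i)$ and $\eta=(\eta^a_i)$ is a standard Brownian motion in $\R^{dn}$. Moreover,
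\begin{equation}\label{bracket}
Z=\tfrac12(\xi^1+\eta^1),\qquad d\langle\xi^a_i,\eta^b_k\rangle=\delta_{ab}\,S_{ik}\,dt,
\end{equation}
where the matrix $S=2\sigma\sigma^T-I$ is symmetric.

\begin{coro}[\cite{hst}]\label{three}
A $\sqrt\lambda$-subgaussian vector $X$ with finitely many values can be written as $G^1-(G^2+G^3)/2$, where each $G^j$ is standard Gaussian.
\end{coro}

\begin{proof}
Use the value of $X$ as the label in theorem \ref{exist}, which applies by theorem \ref{vh}. Given $X$, the vector $G-X$ is a centered Gaussian contraction. By \eqref{bracket} it is the average of two vectors that are standard Gaussian given $X$.
\end{proof}

\section{The cube}\label{seccube}

A bounded random vector $y$ is \emph{multiplicative} if $\E\prod_{i\in I}y_i=0$ for every nonempty $I\subset\{1,\dots,n\}$ (see \cite{jk}). A multiplicative vector with values in $\{-1,1\}^n$ has the law of $\eps$, because its Fourier coefficients vanish. We shall write a bounded subgaussian vector as a sum of bounded multiplicative vectors, and then round each of them.

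\subsection{Conditional means of a truncated Gaussian vector}

Let $T$ be the Euclidean projection of $\R^n$ onto $[-L,L]^n$. It is $1$-Lipschitz, and $T(G)$ is multiplicative. We would like to prescribe the conditional mean of $T(G)$ instead of that of $G$. A multiplier for this constraint would act nonlinearly on $G$, and log-concavity would be lost. We therefore keep the multiplier linear and adjust the target in \eqref{meanind}.

\begin{prop}\label{fixed}
There is a universal $L$ with the following property. Let $X$ be $\sqrt\lambda$-subgaussian, with finitely many values and $\|X\|_\infty\le1/2$. Then $X$ can be coupled with $G$ so that $\E(T(G)\,|\,X)=X$ and the law of $G$ given $X$ is a Gaussian contraction.
\end{prop}

\begin{proof}
Write $X=x_\omega$, where $\omega$ labels the values of $X$, and consider the convex compact set
\[
\mathcal K:=\{z\in\mathcal X\;:\;\|z_k\|_\infty\le1\mbox{ for all }k\}.
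\]
Theorem \ref{vh} gives $2x\in\mathcal K$. For $z\in\mathcal K$, take the coupling of theorem \ref{exist} with target $z$, and define
\[
e_k(z):=\E(G-T(G)\,|\,\omega=k).
\]
The map $e$ is continuous, by theorem \ref{exist} and dominated convergence. By \eqref{conc},
\[
\|e_k(z)\|_\infty\le\max_i\E\big((|G_i|-L)_+\,|\,\omega=k\big)\le b_L:=\int_{L-1}^\infty2e^{-r^2/2}dr .
\]
For $\|t\|_\infty\le1$ we use Jensen's inequality, the independence and symmetry of the coordinates of $G-T(G)$, and the bound $\cosh(t_iu)-1\le t_i^2(\cosh u-1)$. They give
\[
\E e^{t\cdot e_\omega(z)}\le\E e^{t\cdot(G-T(G))}\le e^{v_L|t|^2},\qquad v_L:=\E\cosh\big((|G_1|-L)_+\big)-1 .
\]
Both $b_L$ and $v_L$ tend to $0$ as $L\to\infty$. Fix $L$ so that $\max(b_L,v_L)\le\lambda/2$. By lemma \ref{small}, $e_\omega(z)$ is $\sqrt\lambda$-subgaussian. It is also bounded by $1/2$, so $2e(z)\in\mathcal K$ by theorem \ref{vh}.

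Thus $z\mapsto x+e(z)$ maps $\mathcal K$ continuously into itself, and it has a fixed point $z$ by Brouwer's theorem. For the corresponding coupling,
\[
\E(T(G)\,|\,\omega)=z_\omega-e_\omega(z)=x_\omega .\qedhere
\]
\end{proof}

\subsection{Bounded martingales with orthogonal coordinates}

It remains to decompose $T(G)-X$. Given $X$, this vector is a bounded centered Gaussian contraction. The two martingales $\xi^1,\eta^1$ in \eqref{bracket} have orthogonal coordinates, but they are unbounded. We shall share the noise among $31$ martingales, and always move them tangentially to the level sets of a barrier. Steering a walk in this way is familiar in discrepancy theory \cite{lm}. The difficulty here is to keep the coordinates orthogonal while doing so.

Fix antisymmetric orthogonal $d\times d$ matrices $J_1,\dots,J_{31}$ with $J_jJ_k=-J_kJ_j$ for $j\ne k$. For instance, take $d=2^{31}$ and left multiplication by the generators of the Clifford algebra in which each generator has square $-1$. Let $\mathbf e$ be the first basis vector of $\R^d$. The following lemma is proved in the appendix.

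\begin{lem}\label{control}
Let $w\in\R^{31}$ have at least $16$ nonnegative entries and at least $16$ nonpositive entries. There are $v_1,\dots,v_{31}\in\R^d$, Borel functions of $w$, such that $\sum_j|v_j|^2\le9$ and
\begin{equation}\label{system}
\sum_jv_j=\sum_jJ_jv_j=\tfrac12\mathbf e,\qquad\sum_jw_jv_j=\sum_jw_jJ_jv_j=0 .
\end{equation}
\end{lem}

\begin{prop}\label{split}
Let $F:\R^n\to[-L,L]^n$ be $1$-Lipschitz. Then $F(G)-\E F(G)$ has the law of $y^1+\dots+y^{31}$, where each $y^j$ is multiplicative and $\|y^j\|_\infty$ is bounded by a constant that depends only on $L$.
\end{prop}

\begin{proof}
We use the processes of paragraph \ref{brown}, and write $\xi_i=(\xi_i^a)_a$ and $\eta_i=(\eta_i^a)_a$, which take values in $\R^d$. Note that $|Z_i(t)|\le2L$. Fix an integer $M$, put $t_l=l/M$, and define
\[
Q_i(t):=\sum_{l<M}\Big(|\xi_i(t\wedge t_{l+1})-\xi_i(t\wedge t_l)|^2+|\eta_i(t\wedge t_{l+1})-\eta_i(t\wedge t_l)|^2\Big).
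\]
Let $\zeta$ be the first time at which $\max_iQ_i$ reaches $2d+1$, with $\zeta=1$ if there is no such time. As $M\to\infty$, $Q_i(t)$ tends to $2dt$ uniformly in $t$, in probability. Hence $\PP(\zeta<1)\to0$. Set
\[
\Delta:=\sqrt{18(2d+1)},\qquad r_0:=15\Delta+2L,\qquad\varphi(u):=(|u|-r_0)_+^2 .
\]
By induction on $l$, we construct continuous martingales $y^j_i$, starting from $0$ and stopped at $\zeta$, such that for every $i$ and $t\le\zeta$,
\begin{equation}\label{invariant}
\sum_jy^j_i(t)=Z_i(t),\qquad\sum_j\varphi(y^j_i(t))\le18\,Q_i(t).
\end{equation}
The second relation implies $|y^j_i(t)|\le r_0+\Delta$.

Suppose that the construction has reached time $t_l<\zeta$. Fix $i$ and put $w_j=\varphi'(y^j_i(t_l))$. If fewer than $16$ of the $w_j$ were nonnegative, at least $16$ of the $y^j_i(t_l)$ would be smaller than $-r_0$. This would give
\[
Z_i(t_l)<-16r_0+15(r_0+\Delta)=-2L,
\]
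which is impossible. In the same way, at least $16$ of the $w_j$ are nonpositive. Take the vectors $v_j$ of lemma \ref{control}, and for $t_l\le t\le t_{l+1}\wedge\zeta$ set
\[
y^j_i(t)=y^j_i(t_l)+u_j,\qquad
u_j:=v_j\cdot(\xi_i(t)-\xi_i(t_l))+J_jv_j\cdot(\eta_i(t)-\eta_i(t_l)).
\]
By \eqref{system} and \eqref{bracket},
\[
\sum_ju_j=Z_i(t)-Z_i(t_l),\qquad\sum_jw_ju_j=0,\qquad\sum_ju_j^2\le18\big(Q_i(t)-Q_i(t_l)\big).
\]
Since $\varphi(y+u)\le\varphi(y)+\varphi'(y)u+u^2$, both relations in \eqref{invariant} persist.

Now fix $j$ and two coordinates $i\ne k$. Let $v$ and $v'$ be the vectors used for $y^j_i$ and $y^j_k$ on the current time interval. Since $S$ is symmetric and $J_j$ is antisymmetric, \eqref{bracket} gives
\[
d\langle y^j_i,y^j_k\rangle=S_{ik}\,(v\cdot J_jv'+J_jv\cdot v')\,dt=0 .
\]
By It\^o's formula, $\prod_{i\in I}y^j_i$ is a local martingale for every nonempty $I$. It is bounded and starts from $0$, so $y^j(\zeta)$ is multiplicative.

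Finally, let $M\to\infty$. Along a subsequence, the uniformly bounded family $(y^j(\zeta))_j$ converges in law. Each limit vector is multiplicative and bounded by $r_0+\Delta$. Since $\sum_jy^j(\zeta)=Z(\zeta)$ and $\PP(\zeta<1)\to0$, their sum has the law of $Z(1)$.
\end{proof}

\subsection{Sums of signs and of uniform vectors}

\begin{thm}\label{cube}
For every $s\ge1$ there is an even integer $q(s)$, independent of $n$, such that every $s$-subgaussian vector $X$ with $\|X\|_\infty\le s$ is a sum of $q(s)$ copies of $U$. If $X$ takes its values in $(2\Z)^n$, it is also a sum of $q(s)$ copies of $\eps$.
\end{thm}

\begin{proof}
We can always add two opposite copies to a sum. It is therefore enough to find an even number of terms for each assertion.

Suppose first that $X$ takes its values in $(2\Z)^n$. Proposition \ref{fixed} applies to $X'=\sqrt\lambda X/(2s)$. Write $X'=T(G)-(T(G)-X')$ and apply proposition \ref{split} to $T(G)-X'$, conditionally on each value of $X'$. Multiplicativity is preserved by mixtures of laws and by multiplication by a scalar. Hence $X$ is a sum of $32$ multiplicative vectors bounded by $Cs$, with $C$ universal. Cutting each of them into $\lceil Cs\rceil$ equal parts, we obtain
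\[
X=y^1+\dots+y^q,\qquad q=32\lceil Cs\rceil,\qquad\|y^j\|_\infty\le1,
\]
with each $y^j$ multiplicative.

Given $(y^j)_j$, we round each coordinate $i$ independently of the others, by systematic sampling. Place consecutive half-open intervals of lengths $(1+y^j_i)/2$, $j=1,\dots,q$, on the line. Their total length $(q+X_i)/2$ is an integer. Shift $\Z$ by a uniform variable on $[0,1)$. Put $\eps^j_i=1$ if the $j$-th interval meets the shifted lattice, and $\eps^j_i=-1$ otherwise. Then $\sum_j\eps^j_i=X_i$, and $\eps^j_i$ has conditional mean $y^j_i$. Consequently
\[
\E\prod_{i\in I}\eps^j_i=\E\prod_{i\in I}y^j_i=0\qquad(I\ne\emptyset),
\]
so each $\eps^j$ has the law of $\eps$.

For a general $X$, take $U'$ uniform on the cube and independent of $X$. Let $U''\in[-1,1)^n$ be congruent to $X-U'$ modulo $(2\Z)^n$. Then $U''$ is also uniform on the cube, and
\begin{equation}\label{carry}
X-U'-U''\in(2\Z)^n .
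\end{equation}
This vector is $(s+2)$-subgaussian and bounded by $s+2$, so the first part applies to it. To conclude, take $W$ uniform on $[0,1]^n$ and independent of $\eps$. Then
\begin{equation}\label{twounif}
\eps=\eps W+\eps(1-W)
\end{equation}
is a sum of two copies of $U$.
\end{proof}

\section{Log-concave product measures}\label{secprod}

Let $Y$ have independent coordinates with even log-concave densities. Our statements are invariant under a rescaling of the coordinates, so we assume that $\PP(|Y_i|\ge1)=1/2$. Set
\[
\tau_i(r):=\PP(|Y_i|\ge r)=e^{-N_i(r)} .
\]
The function $N_i$ is convex, with $N_i(0)=0$ and $N_i(1)=\log2$, and it may take the value $+\infty$. In particular $\tau_i(r)\le2^{-r}$ for $r\ge1$. It follows that, for a universal $C$,
\begin{equation}\label{subexp}
\E e^{t\cdot Y}\le e^{C|t|^2}\quad\mbox{whenever }\|t\|_\infty\le1/2 .
\end{equation}

\subsection{From large coordinates to bounded vectors}

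Thanks to theorem \ref{cube} and lemma \ref{small}, it will be enough to represent $X$ up to an error that is bounded in each coordinate. We begin with a fact that is essentially one-dimensional.

\begin{lem}\label{oned}
Let $R$ be independent of $U$, with independent nonnegative integer coordinates such that $\PP(R_i\ge r)\le\tau_i(r)$ for all integers $r\ge1$. Then $RU$ is a sum of $6$ copies of $Y$. Moreover, $U$ is a sum of $12$ copies of $Y$.
\end{lem}

\begin{proof}
We work independently in each coordinate, so we may take $n=1$. For $a\in[0,1]$, apply \eqref{carry} to $aU$. The resulting variable is centered and takes values in $\{-2,0,2\}$, so it is a sum of two symmetric signs. By \eqref{twounif}, $aU$ is a sum of $6$ copies of $U$.

Since $Y$ is symmetric and unimodal, it has the law of $\rho U$ for some $\rho>0$ independent of $U$. We have $\PP(\rho\ge r)\ge\tau_1(r)$, so $R$ and $\rho$ can be coupled with $R\le\rho$. Given $(R,\rho)$, apply the previous construction with $a=R/\rho$ and multiply by $\rho$. This proves the first claim. For the second, write $U=RU+(1-R)U$ with $R$ uniform on $\{0,1\}$.
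\end{proof}

We shall also need the inequality
\begin{equation}\label{cosh}
\cosh(ta)-1\le e^{a^2/\lambda}\,(e^{\lambda t^2/2}-1),\qquad a,t\in\R .
\end{equation}
It follows term by term from $a^{2j}\le j!\,\lambda^je^{a^2/\lambda}$ and $(2j)!\ge2^j(j!)^2$. We fix the constants
\[
\beta:=2/\lambda\ge2,\qquad\kappa:=1+16\beta/\lambda .
\]

\begin{prop}\label{large}
Let $H$ be a random vector with finitely many values and nonnegative integer coordinates. Suppose that for every set $I$ and all integers $r_i\ge1$,
\begin{equation}\label{spread}
\PP(H_i=r_i\mbox{ for all }i\in I)\le\prod_{i\in I}\tau_i(r_i)^\kappa .
\end{equation}
Then there is a sum $\Sigma$ of $54\,q(3)$ copies of $Y$ such that $\|H-\Sigma\|_\infty\le3$.
\end{prop}

\begin{proof}
\emph{Step 1: domination by product vectors.} Take $\eps$ independent of $H$ and set $m_i:=4\eps_i\sqrt{\beta N_i(H_i)}$. This is almost surely finite by \eqref{spread}. For $t\in\R^n$ put $c_i(r):=\cosh\big(4t_i\sqrt{\beta N_i(r)}\big)-1$, so that $c_i\ge0$ and $c_i(0)=0$. Expanding the product and using \eqref{spread} and \eqref{cosh}, we get
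\[
\E e^{t\cdot m}=\E\prod_i(1+c_i(H_i))
\le\prod_i\Big(1+(e^{\lambda t_i^2/2}-1)\sum_{r\ge1}\tau_i(r)\Big)\le e^{\lambda|t|^2/2}.
\]
By corollary \ref{three}, there are standard Gaussian vectors $G^1,G^2,G^3$ with $|m_i|\le2\max_a|G^a_i|$. Assign each coordinate $i$ to an index $a$ that attains this maximum. This gives $H=H^1+H^2+H^3$ with $H^a_i\in\{0,H_i\}$ and
\[
H^a_i\le D^a_i:=\max\{r\in\Z_+\;:\;4\beta N_i(r)\le(G^a_i)^2\}.
\]
From now on we fix $a$ and write $D=D^a$. The coordinates of $D$ are independent. The bound $\PP(|G_1|\ge u)\le e^{-u^2/2}$ gives $\PP(D_i=r)\le\tau_i(r)^{2\beta}$ for $r\ge1$.

\emph{Step 2: hiding $D$ in a larger product vector.} Put $R_i=D_i$ if $D_i\ge1$. If $D_i=0$, draw $R_i\in\Z_+$ with fresh independent randomness, in such a way that overall
\[
\PP(R_i=r)=\tau_i(r)^\beta,\qquad r\ge1 .
\]
This is possible because these numbers are at least $\PP(D_i=r)$ and their sum is less than $1$. The pairs $(D_i,R_i)$ are independent, and
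\[
\PP(R_i\ge r)\le\tau_i(r)\sum_{r'\ge1}2^{-(\beta-1)r'}\le\tau_i(r).
\]
Given $R$, the coordinates of $D$ are independent, $D_i\in\{0,R_i\}$, and $\PP(D_i\ne0\,|\,R)\le2^{-\beta R_i}\le e^{-R_i/\lambda}$.

\emph{Step 3: reduction to the cube.} We now work conditionally on $R$, which takes countably many values. Let $m':=\eps'\sqrt{H^a}$, with fresh independent signs $\eps'$. Since $H^a\le D$, inequality \eqref{cosh} gives
\[
\E(e^{t\cdot m'}|\,R)\le\prod_i\E\big(\cosh(t_i\sqrt{D_i})\,|\,R\big)\le e^{\lambda|t|^2/2}.
\]
By theorems \ref{vh} and \ref{exist}, there is a vector $G$, standard Gaussian given $R$, with $\E(G\,|\,R,m')=m'$ and with conditional variances at most $1$. Define
\[
z_i:=\E(G_i^2-1\,|\,R,m')\in[H^a_i-1,\,H^a_i]\subset[-1,R_i].
\]
Since $\E e^{u(G_1^2-1)}\le e^{2u^2}$ for $|u|\le1/4$, Jensen's inequality gives $\E(e^{t\cdot z}|R)\le e^{2|t|^2}$ for $\|t\|_\infty\le1/4$. The same bound holds for $z/(R+1)$, which is bounded by $1$. By lemma \ref{small}, $z/(R+1)$ is $3$-subgaussian given $R$. Theorem \ref{cube} then yields
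\[
z=\sum_{j=1}^{q(3)}(RU^j+U^j),
\]
where each $U^j$ is uniform on the cube and independent of $R$. By lemma \ref{oned}, $z$ is a sum of $18\,q(3)$ copies of $Y$. Since $\|H^a-z\|_\infty\le1$, summing over $a$ ends the proof.
\end{proof}

\subsection{The representation theorem}

\begin{thm}\label{repr}
There is a universal even integer $q_0$ with the following property. If $Y$ has independent coordinates with even log-concave densities and $X$ satisfies \eqref{laplace}, then $X$ is a sum of $q_0$ copies of $Y$.
\end{thm}

\begin{proof}
Condition \eqref{laplace} is preserved by conditional expectations, and the conclusion is preserved by limits in law. We may therefore assume that $X$ has finitely many values. Fix an integer $K\ge2\kappa+3$. It is enough to represent $X':=X/K$ and to repeat each term $K$ times.

Let $r\ge1$ satisfy $\tau_i(r)>0$, and put $u=N_i(r)/(2r)$. By convexity, $\tau_i(y)\le e^{-2uy}$ for $y\ge r$. Hence
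\[
\E e^{uY_i}\le e^{ur}+\int_r^\infty ue^{uy}e^{-2uy}dy\le2\,\tau_i(r)^{-1/2}.
\]
Apply Markov's inequality to $e^{t\cdot X'}$, with $t_i=KN_i(r_i)/(2r_i)$ for $i\in I$ and $t_i=0$ otherwise. Since $\tau_i(r_i)\le1/2$, we obtain
\[
\PP(X'_i\ge r_i\mbox{ for all }i\in I)\le\prod_{i\in I}2\,\tau_i(r_i)^{(K-1)/2}\le\prod_{i\in I}\tau_i(r_i)^\kappa .
\]
This bound also holds if some $\tau_i(r_i)$ vanishes. In that case $|Y_i|\le r_i$, so \eqref{laplace} forces $X'_i\le r_i/K$.

Thus the integer part of $(X')_+$ satisfies \eqref{spread}, and by symmetry so does the integer part of $(-X')_+$. Proposition \ref{large} provides a sum $\Sigma$ of $108\,q(3)$ copies of $Y$ with
\[
\|X'-\Sigma\|_\infty\le7 .
\]
The vector $X'-\Sigma$ is a sum of a universal number of vectors, each of which satisfies \eqref{subexp}. By H\"older's inequality and lemma \ref{small}, it is $s$-subgaussian for a universal $s\ge7$. By theorem \ref{cube} and lemma \ref{oned}, it is a sum of $12\,q(s)$ copies of $Y$.
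\end{proof}

\subsection{Convex subsets and duality}

We return to mean independence, now without regularization. Let $\mu$ be the law of an integrable vector $Y$, and let $z_1,\dots,z_\ell$ be points that our convex set should avoid. Consider the problem
\begin{equation}\label{primal}
v:=\max\Big\{\sum_k\int\pi_k\,d\mu\;:\;\pi_k\ge0,\ \sum_k\pi_k\le1,\ \int(y-z_k)\,\pi_k(y)\,\mu(dy)=0\Big\}.
\end{equation}
The set defined by the first two constraints is convex and weak-$*$ compact in $L^\infty(\mu)^\ell$. The minimax theorem therefore gives the dual formulation
\begin{equation}\label{dual2}
v=\inf_{h_1,\dots,h_\ell}\int f_h\,d\mu,\qquad f_h(y):=\max\Big(0,\ \max_k\{1+h_k\cdot(y-z_k)\}\Big).
\end{equation}
The two problems give complementary information.

\begin{itemize}
\item A solution of \eqref{primal} defines a label $\omega$, equal to $k$ with probability $\pi_k(Y)$ given $Y$, and to $0$ otherwise. Put $X=z_\omega$ if $\omega\ge1$ and $X=Y$ if $\omega=0$. Then $X$ is a conditional expectation of $Y$, so it satisfies \eqref{laplace}. It belongs to $\{z_1,\dots,z_\ell\}$ with probability at least $v$.

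\item If $v<\delta$, then \eqref{dual2} and Markov's inequality give $h$ such that the convex set $\{f_h<1\}$ has measure larger than $1-\delta$. This set contains none of the points $z_k$.
\end{itemize}

\begin{thm}\label{convex}
For all $\alpha,\delta\in(0,1)$ there is an integer $q=q(\alpha,\delta)$ with the following property. Let $\mu$ be a product of $n$ log-concave probability densities on $\R$, and let $A\subset\R^n$ be a Borel set with $\mu(A)\ge\alpha$.
\begin{enumerate}
\item If $\mu$ and $A$ are symmetric, then $A^{+q}$ contains a convex set of measure at least $1-\delta$.
\item In general, $A^{+(q+1)}-A^{+q}$ contains a convex set of measure at least $1-\delta$.
\end{enumerate}
\end{thm}

If $\mu$ is symmetric and $\mu(A)\ge3/4$, the first assertion applies to $A\cap(-A)$ with $\alpha=1/2$. This is the statement announced in the introduction.

\begin{proof}
After halving $\alpha$ we may assume that $A$ is compact. In the first two steps, $\mu$ is the law of a vector $Y$ normalized as at the beginning of this section.

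\emph{Step 1: sets of almost full measure.} Suppose that $q_0\,\mu(A^c)<\delta/2$. Choose a sequence $(z_k)$ that is dense in the open set $\R^n\setminus A^{+q_0}$. For each $\ell$, theorem \ref{repr} applies to the vector $X$ associated with \eqref{primal}, so
\[
v\le\PP(X\notin A^{+q_0})\le q_0\,\mu(A^c)<\delta/2 .
\]
Fix a ball of measure at least $1-\delta/2$. Intersecting it with $\{f_h<1\}$ gives a convex set $K_\ell$ that avoids $z_1,\dots,z_\ell$ and has $\mu(K_\ell)\ge1-\delta$. By Blaschke's selection theorem, a subsequence of the closures converges in Hausdorff distance to a convex set $K$, and $\mu(K)\ge1-\delta$. An interior point of $K$ belongs to $K_\ell$ for all large $\ell$ in the subsequence, so it is not one of the $z_k$. By density, the interior of $K$ is contained in $A^{+q_0}$. It has the same measure as $K$.

\emph{Step 2: enlarging a symmetric set.} The density of $Y_i$ has total variation $N_i'(0^+)\le\log2<1$. By \cite{bcg}, a sum of three independent variables whose densities have total variation at most $b$ has Fisher information at most $3b^2/2$. Let $\nu$ be the law of the sum of three independent copies of $Y$, and denote its density by $\nu$ as well. For every Borel set $B$ and every $u\in\R^n$,
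\[
|\nu(B+u)-\nu(B)|\le\big\|\sqrt{\nu(\cdot+u)}-\sqrt\nu\big\|_{L^2}\le\|u\cdot\nabla\sqrt\nu\|_{L^2}\le|u| .
\]
The last inequality holds because the Fisher information matrix of $\nu$ is diagonal.

Take $B=A^{+3}$, so that $\nu(B)\ge\alpha^3$, and let $p=\lceil2/\alpha^3\rceil$. If $|u|\le\alpha^3/(2p)$, each of the sets $B+ju$, $0\le j\le p$, has $\nu$-measure at least $\alpha^3/2$. Two of them must intersect. Hence $ju\in B-B=A^{+6}$ for some $1\le j\le p$. Since $0\in A^{+6}$, it follows that $p!\,u\in A^{+6p!}$. Thus $A^{+6p!}$ contains the centered Euclidean ball of radius $\alpha^3/2$. Consequently, for every $t>0$, the closed $t$-neighborhood $A_t$ of $A$ lies in $A^{+q_1}$ for some $q_1=q_1(\alpha,t)$.

A log-concave density on the line satisfies a Poincar\'e inequality whose constant is at most a universal multiple of its variance \cite{bobkov}. By tensorization, $\mu$ satisfies a Poincar\'e inequality with a universal constant $C$. Applying it to $\min(t,\mathrm{dist}(\cdot,A))$ gives $\mu(A_t^c)\le C/(\alpha t^2)$. For $t$ large enough in terms of $\alpha$ and $\delta$, step 1 applies to $A_t$. This proves the first assertion with $q=q_0q_1$. It then holds for every larger even $q$ as well.

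\emph{Step 3: the general case.} Let $Y$ and $Y'$ be independent with law $\mu$. The coordinates of $Y-Y'$ are independent and have even log-concave densities, and $\PP(Y-Y'\in A-A)\ge\alpha^2$. The first assertion, with parameters $\alpha^2$ and $\alpha\delta$, gives a convex set $K\subset A^{+q}-A^{+q}$ such that $\PP(Y-Y'\notin K)\le\alpha\delta$. Conditioning on $Y'\in A$, we find $y'\in A$ with $\mu(K+y')\ge1-\delta$. Finally, $K+y'\subset A^{+(q+1)}-A^{+q}$.
\end{proof}

The differences in the second assertion cannot be removed. Let $\mu$ be the product of standard exponential laws on $\R_+$, and let $A=\{y\in\R^n_+:\max_iy_i\ge\frac12\log n\}$. Then $\mu(A)\to1$ and $A^{+q}\subset A$ for every $q$. On the other hand, a convex set of measure at least $1/2$ contains its $\mu$-barycenter, whose coordinates are at most $2$. For large $n$ it cannot be contained in $A$.

The same duality applies to the discrete cube. The next statement concerns integer sums, and differs from Talagrand's combinatorial conjecture on unions of sets \cite{tal10}.

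\begin{coro}\label{discrete}
Let $q=q(2)$, and let $A\subset\{-1,1\}^n$ have density at least $1-1/(4q)$. There is a set $B\subset\{-1,1\}^n$ of density at least $1/2$ such that $2z\in A^{+q}$ for every integer point $z$ of the convex hull of $B$.
\end{coro}

\begin{proof}
Take $Y=\eps$ in \eqref{primal}, and let the $z_k$ be the points of $\{-1,0,1\}^n$ with $2z_k\notin A^{+q}$. The associated vector $2X$ takes values in $\{-2,0,2\}^n$ and is $2$-subgaussian. By theorem \ref{cube} it is a sum of $q$ copies of $\eps$, so $v\le1/4$. Choose $h$ with $\E f_h(\eps)<1/2$, and set $B=\{f_h<1\}\cap\{-1,1\}^n$.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Lemma \ref{control}}

For $j\ne k$ the matrix $J_jJ_k$ is antisymmetric. Hence the vectors $J_1x,\dots,J_{31}x$ are orthonormal for every unit vector $x$. Let $P$ and $P'$ be orthogonal projections of rank at most $2$. Applying Bessel's inequality to orthonormal bases of their ranges gives
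\[
\sum_j\|PJ_jP'\|_{HS}^2\le4 .
\]
So $\|PJ_jP'\|\le1/2$ for all but at most $15$ indices $j$.

We claim that \eqref{system} has a solution with $\sum_j|v_j|\le3$. The set of quadruples
\[
\Big(\sum_jv_j,\ \sum_jJ_jv_j,\ \sum_jw_jv_j,\ \sum_jw_jJ_jv_j\Big),\qquad\sum_j|v_j|\le3,
\]
is convex and compact. Its support function at $(a,a',b,b')$ equals $3\theta$, where
\[
\theta:=\max_j|u_j-J_ju_j'|,\qquad u_j:=a+w_jb,\qquad u'_j:=a'+w_jb' .
\]
By separation, it is enough to show that $\frac12\mathbf e\cdot(a+a')\le3\theta$.

Let $P$ and $P'$ project onto $\mathrm{span}(a,b)$ and $\mathrm{span}(a',b')$. If $\|PJ_jP'\|\le1/2$, then
\[
|u_j'|=|J_ju'_j|\le|PJ_ju'_j|+|(I-P)(J_ju'_j-u_j)|\le\tfrac12|u_j'|+\theta .
\]
Thus $|u_j'|\le2\theta$ and $|u_j|\le3\theta$. By the assumption on $w$, these bounds hold for some $j$ with $w_j\ge0$ and for some $k$ with $w_k\le0$. The pair $(a,a')$ is a convex combination of $(u_j,u'_j)$ and $(u_k,u'_k)$. Therefore $|a|\le3\theta$ and $|a'|\le2\theta$, which proves the claim.

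The solution of \eqref{system} with least Euclidean norm then satisfies $\sum_j|v_j|^2\le9$. It is given by a pseudo-inverse, so it is a Borel function of $w$. \qed

\subsection*{Proof of theorem \ref{exist}}

Denote the objective in \eqref{dual} by $\mathcal D_x(a,h)$. Since $G$ and $x_\omega$ are centered, $\mathcal D_x$ does not change when the same pair is added to all the $(a_k,h_k)$. As in \cite{ccg}, we remove this invariance and then use convexity to bound the multipliers. We work on the subspace where $\sum_kp_k(a_k,h_k)=0$, and put
\[
\bar\psi(g):=\max_k(a_k+h_k\cdot g),\qquad
\mathcal H_x(a,h):=\E\bar\psi(G)-\sum_kp_k(a_k+h_k\cdot x_k).
\]
Then $\mathcal D_x\ge\mathcal H_x+\log\min_kp_k$. Since $\bar\psi$ is convex and $x\in\mathcal X$,
\[
\mathcal H_x(a,h)\ge\E\bar\psi(G)-\E\bar\psi(x_\omega)\ge\E\bar\psi(G)-\E\bar\psi(G/2)\ge0 .
\]
Suppose that $\mathcal H_x(a,h)=0$. The vector $G$ has the law of $G/2$ plus an independent nondegenerate Gaussian vector, so equality in Jensen's inequality forces $\bar\psi$ to be affine. All the $h_k$ are then equal, and they vanish by the normalization. It follows that $\max_ka_k=\mathcal H_x(a,0)=0$, and the normalization gives $a=0$.

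Now $\mathcal H_x(a,h)$ is jointly continuous and positively homogeneous in $(a,h)$, and $\mathcal X$ is compact. Hence there is $c>0$ such that $\mathcal H_x(a,h)\ge c\,|(a,h)|$ for all $x\in\mathcal X$. Minimizers of $\mathcal D_x$ therefore exist and are bounded uniformly in $x$.

The soft maximum is strictly convex except along constant vectors. So $\mathcal D_x$ can be affine in a direction $(a',h')$ only if $a'_k+h'_k\cdot g$ is independent of $k$ for almost every $g$. In the normalized subspace this forces $(a',h')=0$. The minimizer is thus unique, and uniqueness together with the uniform bound gives its continuity in $x$.

By the invariance, the normalized minimizer is an unconstrained minimizer. Let $\pi_k(g)$ be the right-hand side of \eqref{coupling}, so that $\sum_k\pi_k=1$. Differentiating $\mathcal D_x$ with respect to $a_k$ and $h_k$ gives
\[
\E\,\pi_k(G)=p_k,\qquad\E\big(G\,\pi_k(G)\big)=p_kx_k .
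\]
The first identity says that $\omega$ has the prescribed law, and the second is \eqref{meanind}. \qed

\end{document}
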